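\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\co}{\colon\thinspace}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\mathcal D}
\newcommand{\Int}{\operatorname{int}}

\begin{document}
\sloppy

\title{Degree one maps can increase the Heegaard genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct degree one maps $M\to N$ between closed orientable
$3$-manifolds such that the Heegaard genus of $M$ is smaller than that
of $N$. Our smallest example goes from genus at most five to genus six.
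There are also examples between hyperbolic manifolds, in which the genus
grows by a definite factor. More generally, every $N$ receives a degree
one map from a manifold whose genus is at most the rank of $\pi_1N$ plus
the width of $N$. As a consequence, the rank is the largest additive
lower bound for the Heegaard genus which is monotone under degree one
maps.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $M$ and $N$ be closed oriented $3$-manifolds. One says that $M$
\emph{$1$-dominates} $N$ if there is a map $M\to N$ of degree one. A
guiding principle in the study of such maps is that $M$ should be at
least as complicated as $N$, and much of the subject consists in finding
the invariants for which this is true. It is true for Gromov's simplicial
volume \cite{Gr} and for the Seifert volume of Brooks and Goldman
\cite{BG}. Derbez and Wang \cite{DW} proved that the latter is positive
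on some finite cover of each non-trivial graph manifold, and in this way
they determined the prime targets whose sets of mapping degrees are
always finite. The principle also holds for the \emph{rank} $r(N)$, the
least number of generators of $\pi_1N$, because a degree one map is
surjective on fundamental groups.

The oldest measure of the complexity of $N$ is its Heegaard genus $g(N)$.
For this invariant the principle has been a long-standing open problem.

\begin{question}[see \cite{W}, \cite{BW2}, \cite{L3}]\label{q}
If $M$ $1$-dominates $N$, is it true that $g(M)\ge g(N)$?
\end{question}

The case $M=S^3$ is the Poincar\'e conjecture. We answer Question \ref{q}
in the negative.

\begin{theorem}\label{main}
For every $n\ge2$ there is a degree one map $M\to N$ between closed
oriented $3$-manifolds with
$$g(M)\le 2n+1\qquad\text{and}\qquad g(N)=3n.$$
The target is the connected sum of $n$ copies of a Seifert manifold. For
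$n=2$ one can obtain $M$ by an integral surgery on a null-homotopic knot
in $N$.
\end{theorem}

\begin{remark}
Since $g(M)\ge r(M)\ge r(N)$, Question \ref{q} has a positive answer when
$r(N)=g(N)$. Li \cite{L3} gave a positive answer for the maps which pinch
the exterior of a knot in a homology sphere onto a solid torus. Manifolds
with $r(N)<g(N)$ were found by Boileau and Zieschang \cite{BZ} among
Seifert manifolds, by Schultens and Weidmann \cite{SW} among graph
manifolds, and by Li \cite{L2} among hyperbolic manifolds. As far as we
know, no counterexample to Question \ref{q} has been given before.
\end{remark}

Essential spheres and tori are not responsible for the phenomenon.

\begin{theorem}\label{hyp}
There are a number $\varepsilon>0$ and a sequence of degree one maps
$M_n\to N_n$ between closed oriented hyperbolic $3$-manifolds such that
$g(N_n)\to\infty$ and
$$g(M_n)\le(1-\varepsilon)\,g(N_n).$$
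\end{theorem}

Next we ask how small the genus of a manifold which $1$-dominates $N$ can
be. Define the \emph{width} $w(N)$ as the least integer $w$ such that $N$
has a Morse function whose regular level surfaces are all connected and
of genus at most $w$. One has $w(N)\le g(N)$. Unlike the genus, the width
stays bounded when many copies of a fixed piece are put in a row. Theorem
\ref{hyp} is deduced from the following estimate, and Theorem \ref{main}
from a refinement of its proof.

\begin{theorem}\label{width}
Every closed oriented $3$-manifold $N$ is $1$-dominated by a closed
oriented $3$-manifold $M$ with
$$g(M)\le r(N)+w(N).$$
It is also $1$-dominated by a hyperbolic manifold of genus at most
$r(N)+w(N)+c_0$, where $c_0$ is a universal constant.
\end{theorem}

This shows that, after taking connected sums, the rank is the only
obstruction. Write $g_1(N)$ for the least genus of a manifold which
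$1$-dominates $N$, and $N^{\#n}$ for the connected sum of $n$ copies of
$N$.

\begin{corollary}\label{cor}
(i) For every closed oriented $3$-manifold $N$,
$$\lim_{n\to\infty}\frac{g_1(N^{\#n})}{n}=r(N).$$

(ii) Let $C>0$. The inequality $g(N)\le C\,g(M)$ holds for all degree one
maps $M\to N$ if and only if $g(N)\le C\,r(N)$ holds for all $N$.

(iii) Let $\sigma$ be a real valued invariant of closed oriented
$3$-manifolds which is additive under connected sum, is bounded above by
the Heegaard genus, and satisfies $\sigma(M)\ge\sigma(N)$ whenever $M$
$1$-dominates $N$. Then $\sigma(N)\le r(N)$ for all $N$.
\end{corollary}

We do not know whether a constant as in (ii) exists.

The paper is organized as follows.

Section \ref{2} recalls the results on Heegaard splittings that we use,
including the examples of Boileau--Zieschang and of Li. We check there
that both handlebodies of a minimal splitting of a Boileau--Zieschang
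manifold have a core curve which is null-homotopic in the manifold.

In Section \ref{3} we introduce chains, and an operation which adds
labelled handles to a singular surface. We then construct the hyperbolic
manifolds needed for Theorems \ref{hyp} and \ref{width}.

Section \ref{4} contains the proofs of the main results. The idea is to
sweep out $N$ by singular surfaces of \emph{constant} genus. Each of them
is a level surface together with $r(N)$ handles which carry generators of
$\pi_1N$, and some spare handles which are mapped trivially. When the
level surface needs a new handle, we make it out of a spare one by
sliding over the generators. When it loses a handle, we undo such slides
and recover a spare one. A Heegaard splitting of $N$ has to pay for each
new handle, whereas a degree one map can use the same spare handle many
times. The use of trivially mapped handles to normalize a map of a
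surface is familiar from Livingston \cite{Lv} and Dunfield--Thurston
\cite{DT}. A reader who only wants one counterexample can read
Subsections \ref{2.1}, \ref{2.2}, \ref{2.4} and \ref{4.1}.

For the standard terminology of Heegaard splittings we refer to
\cite{S1}. Further references are given at the start of the subsections
where they are needed.

Throughout, $3$-manifolds are compact, connected and orientable, and
surfaces are orientable. We write $\nu(K)$ for an open regular
neighborhood of $K$. A map of degree $-1$ counts as a degree one map,
since we are free to orient its domain.

\section{Heegaard genus and rank of $3$-manifolds}\label{2}

\subsection{Compression bodies, genus and Nielsen equivalence}\label{2.1}
We follow \cite{S1}, \cite{Ha} and \cite{CG}.

Let $F$ be a closed connected surface, possibly a sphere. A
\emph{compression body over $F$} is a $3$-manifold $C$ obtained from
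$F\times[0,1]$ by attaching $m\ge0$ one-handles to $F\times\{1\}$. We put
$\bd_-C=F\times\{0\}=F$, and we denote the other boundary component by
$\bd_+C$. If $F$ is a sphere, then capping it with a ball turns $C$ into
a handlebody of genus $m$.

If $Y$ has connected or empty boundary, then $g(Y)$ is the least genus of
a handlebody from which $Y$ is obtained by attaching $2$-handles and
$3$-handles. The theorems of Haken and Grushko give
\begin{equation}\label{add}
g(N\#N')=g(N)+g(N'),\qquad r(N\#N')=r(N)+r(N')
\end{equation}
for closed manifolds. For irreducible manifolds with connected non-empty
boundary, the version of Haken's theorem for discs (\cite{CG}, see also
\cite{S3}) gives
\begin{equation}\label{badd}
g(Y\natural Y')=g(Y)+g(Y'),
\end{equation}
where $\natural$ is the boundary connected sum. If $\bd Y$ and $\bd Y'$
are connected of genus $s$, then amalgamation of Heegaard splittings
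gives
\begin{equation}\label{amal}
g(Y\cup_\varphi Y')\le g(Y)+g(Y')-s
\end{equation}
for every gluing homeomorphism $\varphi$.

An $m$-tuple in a group $\Gamma$ is the same thing as a homomorphism from
the free group of rank $m$ to $\Gamma$. Two tuples are \emph{Nielsen
equivalent} if they differ by an automorphism of this free group. If
$x=(x_1,\dots,x_r)$ generates $\Gamma$, then
\begin{equation}\label{nielsen}
(\delta_1,\dots,\delta_l,x_1,\dots,x_r)\ \text{ is Nielsen equivalent to }\
(x_1,\dots,x_r,1,\dots,1)
\end{equation}
for all $\delta_1,\dots,\delta_l\in\Gamma$, since each $\delta_i$ is a
word in the $x_j$. We also use the following classical fact.

\begin{lemma}[\cite{Z}, \cite{Mc}]\label{slides}
Let $H$ be a handlebody and let $\Delta\subset\bd H$ be a disc containing
the base point. Every automorphism of $\pi_1H$ is induced by a
homeomorphism of $H$ which is the identity on $\Delta$.
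\end{lemma}

Indeed, Nielsen's generators of the automorphism group are realized by
exchanging, reversing and sliding handles away from $\Delta$.

\subsection{Surgery on null-homotopic knots}\label{2.2}
The next lemma is due to Boileau and Wang \cite{BW1}. We include the
short proof.

\begin{lemma}\label{surgery}
If $M$ is obtained by Dehn surgery on a null-homotopic knot $K$ in a
closed $3$-manifold $N$, then $M$ $1$-dominates $N$.
\end{lemma}

\begin{proof}
By the homotopy extension property, the identity of $N$ is homotopic to a
map which sends the closure of $\nu(K)$ to a point $p$. Restrict this map
to $N\setminus\nu(K)$ and extend it to $M$ by sending the new solid torus
to $p$. The degree can be computed at a point other than $p$, so it is
still one.
\end{proof}

\subsection{Complicated gluings}\label{2.3}
The results of this subsection come from \cite{He} and \cite{L1}. They
are only needed for the statements about hyperbolic manifolds.

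Let $\Sigma$ be a closed surface of genus at least two and let $d$ be the
distance in its curve graph. If $\Sigma$ is a boundary component of $Y$,
let $\D(Y)$ be the set of essential curves on $\Sigma$ which bound discs
in $Y$.

\begin{lemma}[Hempel \cite{He}]\label{far}
Let $H$ and $H'$ be handlebodies with boundary $\Sigma$. There is a
homeomorphism $\psi$ of $\Sigma$ such that the distance from
$\psi^i\D(H')$ to $\D(H)\cup\D(H')$ tends to infinity with $i$.
\end{lemma}

The closures of $\D(H)$ and $\D(H')$ in the space of projective measured
laminations are nowhere dense \cite{Ma}, and Hempel's argument applies to
any pseudo-Anosov map whose two fixed points avoid them. Since any
essential curve $c$ is at finite distance from $\D(H')$, the distance
from $\psi^i(c)$ to $\D(H)\cup\D(H')$ tends to infinity as well.

\begin{theorem}[Li \cite{L1}]\label{gluing}
Let $Y$ be irreducible, with connected compressible boundary $\Sigma$ of
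genus at least two. Let $C$ be a handlebody, or a compression body with
at least one handle over a surface of positive genus, whose outer
boundary is homeomorphic to $\Sigma$. There is a number $k$ such that,
for every gluing map $\varphi$ with $d(\D(Y),\varphi\D(C))\ge k$:

(i) $Y\cup_\varphi C$ is irreducible, and every incompressible torus in
it can be isotoped off $\Sigma$;

(ii) if $C$ is a handlebody, then $g(Y\cup_\varphi C)=g(Y)$.
\end{theorem}

For part (i) see also \cite{S2}. Gluing maps with arbitrarily large
distance exist by Lemma \ref{far}. Indeed $\D(Y)$ is contained in the
disc set of a handlebody, obtained by filling in the characteristic
compression body of $\bd Y$, and the same is true of $\D(C)$.

\subsection{Manifolds whose rank is less than their genus}\label{2.4}
The sources for this subsection are \cite{BZ} and \cite{L2}.

Let $S$ be the Seifert manifold over the sphere with invariants
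$(\frac12,\frac12,\frac12,\frac13)$. Its fundamental group is
$$\pi=\la s_1,s_2,s_3,s_4,h\mid h\text{ central},\
s_1^2h=s_2^2h=s_3^2h=s_4^3h=s_1s_2s_3s_4=1\ra$$
and its Euler number is $11/6$ up to sign.

\begin{theorem}[Boileau--Zieschang \cite{BZ}]\label{BZ}
A Seifert manifold over the orbifold $S^2(2,2,2,\alpha)$, with
$\alpha\ge3$ odd and with Euler number different from $\pm1/(2\alpha)$,
has rank two and Heegaard genus three. In particular $g(S)=3$.
\end{theorem}

We say that a handlebody $H$ in a closed manifold $N$ \emph{has a null
core} if some member of a free basis of $\pi_1H$ is trivial in $\pi_1N$.
By Lemma \ref{slides}, $H$ then contains a knot $K$ which is
null-homotopic in $N$ and such that $H\setminus\nu(K)$ is a compression
body over $\bd\nu(K)$.

\begin{lemma}\label{null}
The manifold $S$ has a Heegaard splitting $H\cup H'$ of genus three in
which both $H$ and $H'$ have a null core.
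\end{lemma}

\begin{proof}
We first recall why $x=s_1s_2$ and $y=s_2s_3$ generate $\pi$. Since
$s_i^{-1}=s_ih$ for $i\le3$, we have
$$s_2xs_2^{-1}=x^{-1}h^{-2},\qquad s_2^{-1}ys_2=y^{-1}h^{-2}.$$
As $s_2^2$ is central and $s_2,x,y$ generate $\pi$, the subgroup
$\la x,y,h\ra$ is normal. In the quotient all the $s_i$ are equal to one
element whose square and cube are trivial. Thus $\pi=\la x,y,h\ra$, and
since $h$ is central, $\la x,y\ra$ is normal too. In $\pi/\la x,y\ra$ put
$s=s_1$. Then $s_2=s_4=s^{-1}$, $s_3=s$ and $h=s^{-2}$. The relation
$s_2^2h=1$ gives $s^4=1$, and $s_4^3h=1$ gives $s^5=1$. So this quotient
is trivial, and $\pi=\la x,y\ra$.

Let $D_1,\dots,D_4$ be small discs around the cone points of the base.
Over their complement the fibration is a product, and the $s_i$ are
represented by the standard loops around the $D_i$ in a section. Let $T$
be a thickened tripod which joins the base point to $D_1,D_2,D_3$ along
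the standard arcs. It is a hexagon, with one side on each of
$\bd D_1,\bd D_2,\bd D_3$ and with three free sides
$e_{12},e_{23},e_{31}$. The standard arc to $D_4$ leaves $T$ through
$e_{31}$. Divide the fiber into two intervals $I$ and $I'$.

Let $H$ be the union of the ball $T\times I$ and the three solid tori
over $D_1,D_2,D_3$. The fundamental group of the $i$-th solid torus is
generated by $s_i$, because $h=s_i^{-2}$ there. So $H$ is a handlebody of
genus three, with a basis whose image in $\pi$ is $(s_1,s_2,s_3)$. This
triple is Nielsen equivalent to $(s_1,x,y)$, hence to $(x,y,1)$ by
\eqref{nielsen}.

The closure of the complement of $T\cup D_1\cup D_2\cup D_3$ in the base
is a disc with one cone point. Its preimage $V$ is a solid torus. The
closure $H'$ of $S\setminus H$ is the union of $V$ and the ball
$T\times I'$, which meet in the three discs $e_{ij}\times I'$. So $H'$ is
a handlebody of genus three. Put the base point in $T\times I'$, join it
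to $V$ across $e_{31}$, and let $c$ generate $\pi_1V$. The loop $s_1$ can
be drawn in $H'$ so that it crosses $e_{31}$ and $e_{12}$ once each, and
the loop $s_3$ so that it crosses $e_{23}$ and $e_{31}$ once each. By van
Kampen's theorem $(c,s_1,s_3)$ is a basis of $\pi_1H'$. The loop $s_4$ is
a power of $c$, so $(c,s_4s_1,s_3s_4)$ is another basis. Its image in
$\pi$ is $(c,y^{-1},x^{-1})$, which is Nielsen equivalent to $(x,y,1)$.
\end{proof}

Li's closed hyperbolic manifolds with rank less than genus are obtained
by capping off manifolds with boundary. We need his example before it is
capped off.

\begin{theorem}[Li \cite{L2}]\label{X}
There is an irreducible $3$-manifold $X$, with connected non-empty
boundary and containing no incompressible torus, such that $r(X)<g(X)$.
\end{theorem}

Such a manifold is neither a ball nor a solid torus, so $\bd X$ has genus
at least two.

\section{Chains, singular surfaces and hyperbolic manifolds}\label{3}

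\subsection{Chains}\label{3.1}
The notion below is a variant of the decompositions used in thin position
\cite{ST}.

A \emph{chain} of a closed manifold $N$ is a decomposition
$$N=B_0\cup W_1\cup\dots\cup W_k\cup B_1$$
along disjoint closed connected surfaces $F_0,\dots,F_k$ with the
following properties. The pieces $B_0$ and $B_1$ are balls, with
$\bd B_0=F_0$ and $\bd B_1=F_k$. Each $W_j$ has boundary
$F_{j-1}\sqcup F_j$ and is a compression body over one of these two
surfaces. The \emph{width} of the chain is the largest genus of the
$F_j$.

A Morse function with connected regular levels gives a chain, once its
critical values are made distinct. Conversely a chain gives such a
function, with levels of genus at most the width. Hence $w(N)$ is the
least width of a chain of $N$.

A Heegaard splitting becomes a chain when a ball is chosen in each
handlebody. Chains of $N$ and $N'$ can be concatenated to a chain of
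$N\#N'$ by deleting the last ball of the first and the first ball of the
second. Therefore
\begin{equation}\label{wsum}
w(N)\le g(N),\qquad w(N\#N')\le\max\{w(N),w(N')\}.
\end{equation}

Let $C$ be a compression body with $m$ handles over $F$. A \emph{marking}
of $C$ consists of a presentation of $C$ as $F\times[0,1]$ with handles
attached, and of the following data:

(1) a disc $D\subset F$ such that the feet of the handles lie in the
interior of $D\times\{1\}$;

(2) a point $z\in\Int D$ such that $(z,1)$ lies in none of the feet;

(3) a free basis $a=(a_1,\dots,a_m)$ of $\pi_1(H_D,z)$, where $H_D$ is
the handlebody formed by $D\times[0,1]$ and the handles.

We call $\{z\}\times[0,1]$ the \emph{vertical arc} of the marking. It
joins $\bd_-C$ to $\bd_+C$. Note that $C$ is homotopy equivalent,
relative to $F$, to the wedge at $z$ of $F$ and $m$ circles representing
the $a_i$. If $F$ is a sphere, then $\pi_1H_D=\pi_1C$, so any basis of
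$\pi_1C$ can be used in (3).

A marking can be moved by an isotopy of $C$ so that its vertical arc ends
at a prescribed point of a prescribed boundary component. Thus, given a
chain, we can mark $W_1,\dots,W_k$ one after another so that their
vertical arcs form a single arc from $F_0$ to $F_k$. We always do so, and
we identify the fundamental groups based at the points of this arc.

\subsection{Adding handles to a singular surface}\label{3.2}
Let $Y$ be a path connected space. A \emph{singular surface} in $Y$ is a
map $u\co F\to Y$ from a closed connected surface. Two singular surfaces
$u\co F\to Y$ and $u'\co F'\to Y$ are \emph{equivalent} if $u$ is
homotopic to $u'\circ\varphi$ for some homeomorphism $\varphi\co F\to F'$.
We impose no condition on orientations or base points.

Fix $z\in F$ and a tuple $\gamma=(\gamma_1,\dots,\gamma_m)$ in
$\pi_1(Y,u(z))$. Take a marked compression body $C$ over $F$ with $m$
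handles and with base point $z$. There is a map $U\co C\to Y$, unique up
to homotopy relative to $F$, such that $U|_F=u$ and $U_*(a_i)=\gamma_i$.
We denote by
$$\la u;\gamma\ra$$
the equivalence class of the singular surface $U|_{\bd_+C}$. Its genus is
$m$ plus the genus of $F$. When $u$ is the inclusion of a surface
$F\subset Y$, we write $\la F;\gamma\ra$.

\begin{lemma}\label{invariance}
The class $\la u;\gamma\ra$ does not depend on the choice of the marked
compression body. It is unchanged when $\gamma$ is replaced by a Nielsen
equivalent tuple.
\end{lemma}

\begin{proof}
Two discs containing $z$ in their interiors are isotopic by an isotopy of
$F$ fixing $z$. Using such an isotopy, and then moving the feet inside
the disc, we may assume that two given marked compression bodies differ
only in their bases. Apply Lemma \ref{slides} to $H_D$ and the disc
$(D\times\{0\})\cup(\bd D\times[0,1])$. We get a homeomorphism of $H_D$
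which takes one basis to the other and extends by the identity to a
homeomorphism $\Phi$ of $C$. The two maps $C\to Y$ agree, up to homotopy,
after one of them is composed with $\Phi$. So their restrictions to
$\bd_+C$ are equivalent.

If $\gamma'$ is Nielsen equivalent to $\gamma$, then the same map $U$
takes some other basis of $\pi_1H_D$ to $\gamma'$. The second assertion
therefore follows from the first.
\end{proof}

\begin{lemma}\label{stack}
Let $W$ be a marked compression body with basis $a$, let $U\co W\to Y$ be
a map, and put $u_\pm=U|_{\bd_\pm W}$. Identify the base points of $u_-$
and $u_+$ along the image of the vertical arc. Then for every tuple
$\gamma$,
$$\la u_+;\gamma\ra=\la u_-;U_*(a),\gamma\ra.$$
\end{lemma}

\begin{proof}
Let $m$ be the length of $\gamma$. Attach $m$ more one-handles to
$\bd_+W$, with feet in a small disc around $(z,1)$, and call the result
$W'$. The vertical arc and the cores of the new handles define loops
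$b_1,\dots,b_m$ based at $z$. Extend $U$ over $W'$ so that
$U_*(b_i)=\gamma_i$.

Now $W'$ is a marked compression body over $\bd_-W$ with basis $(a,b)$,
so $U|_{\bd_+W'}$ represents the right hand side. On the other hand, a
collar of $\bd_+W$ in $W$ together with the new handles is a marked
compression body over a parallel copy of $\bd_+W$, with basis $b$. So
$U|_{\bd_+W'}$ also represents the left hand side.
\end{proof}

\subsection{Constructions of hyperbolic manifolds}\label{3.3}
The first lemma will provide the targets in Theorem \ref{hyp}. It uses
Li's method \cite{L2} of taking boundary connected sums and capping off.
Our only change is to lower the genus of the boundary after each sum, so
that the width stays bounded.

\begin{lemma}\label{targets}
Let $X$ be as in Theorem \ref{X}. For every $n\ge2$ there is a closed
hyperbolic $3$-manifold $N_n$ with
$$g(N_n)=n\,g(X),\qquad r(N_n)\le n\,r(X),\qquad w(N_n)\le2g(X).$$
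\end{lemma}

\begin{proof}
Let $s\ge2$ be the genus of $\bd X$, so that $s\le g(X)$. Write a
handlebody $V$ of genus $2s$ as the union of a handlebody $V'$ of genus
$s$ and a compression body $C$ over $\bd V'$. Then
$\D(C)\subset\D(V)$.

We construct by induction irreducible manifolds $P_n$ with no
incompressible torus, with connected boundary of genus $s$, and with
$g(P_n)=n\,g(X)$ and $r(P_n)\le n\,r(X)$. Start with $P_1=X$. Given
$P_n$, put $Y_n=P_n\natural X$. This manifold is irreducible, it contains
no incompressible torus, and its boundary is compressible of genus $2s$.
By \eqref{badd} we have $g(Y_n)=(n+1)g(X)$. Choose
$\varphi\co\bd V\to\bd Y_n$ with $d(\D(Y_n),\varphi\D(V))$ so large that
Theorem \ref{gluing} applies both to $V$ and to $C$, and set
$$P_{n+1}=Y_n\cup_\varphi C,\qquad
N_{n+1}=Y_n\cup_\varphi V=P_{n+1}\cup V'.$$
Both manifolds are irreducible. Neither contains an incompressible torus,
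since there is none in $Y_n$, $C$ or $V$. We pass from $Y_n$ to $P_{n+1}$
and then to $N_{n+1}$ by attaching handles of index at least two, which
increases neither the genus nor the rank. Since $g(N_{n+1})=g(Y_n)$, both
manifolds have genus $(n+1)g(X)$, and both have rank at most $(n+1)r(X)$.
This completes the induction.

By geometrization, a closed irreducible manifold without incompressible
tori is hyperbolic or is a Seifert manifold of Heegaard genus at most
two. So $N_n$ is hyperbolic.

Finally we describe a chain of $N_n$ which passes through the surfaces
$\bd P_1,\bd Y_1,\bd P_2,\dots,\bd P_n$. A minimal splitting of $X$ leads
from a ball to $\bd P_1$ through a surface of genus $g(X)$. The region
between $\bd P_j$ and $\bd Y_j$ is $(\bd P_j\times[0,1])\natural X$. The
same splitting divides it into compression bodies over $\bd P_j$ and over
$\bd Y_j$, which meet along a surface of genus $s+g(X)$. The region
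between $\bd Y_j$ and $\bd P_{j+1}$ is the compression body $C$, and the
last piece is the handlebody $V'$. The width of this chain is
$s+g(X)\le2g(X)$.
\end{proof}

The second lemma will provide the domains. Without the bound on the
genus, it is a well known consequence of Myers' theorem and Lemma
\ref{surgery}, see \cite{BW1}.

\begin{lemma}\label{domains}
There is a constant $c_0$ such that every closed $3$-manifold $M$ is
$1$-dominated by a closed hyperbolic $3$-manifold $M'$ with
$g(M')\le g(M)+c_0$.
\end{lemma}

\begin{proof}
Let $V$ be a handlebody of genus two. By Myers' theorem \cite{My}, $V$
contains a null-homotopic knot $J$ whose exterior $V_J$ is irreducible,
has incompressible boundary, and contains no essential annulus or torus.
Fix $J$, and let $c$ be the genus of a Heegaard splitting of $V_J$ which
separates its two boundary components. Every manifold obtained from $V$
by surgery on $J$ has genus at most $c$.

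Take a Heegaard splitting $M=H\cup_\Sigma H'$ of genus
$p=\max\{g(M),2\}$. By Lemma \ref{far} there is a one-holed torus
$P\subset\Sigma$ such that $\bd P$ has distance at least three from
$\D(H)\cup\D(H')$. Let $Q$ be the closure of $\Sigma\setminus P$.
Identify $V$ with a regular neighborhood of $P$ in $M$. Its exterior is
$$E=H\cup_QH'.$$

\emph{Step 1: $g(E)\le p+2$.} Let $\Sigma_0$ be the complement in
$\Sigma$ of an open disc in $P$. It is obtained from $Q$ by attaching two
bands, and $H'$ is obtained from $\Sigma_0\times[0,1]$ by attaching $p$
two-handles. So $E$ is obtained from $H$ by attaching two one-handles and
then $p$ two-handles.

\emph{Step 2: $E$ is irreducible, has incompressible boundary, and
contains no incompressible torus.} Every curve of $\D(H)\cup\D(H')$ meets
$\bd P$, so $P$ and $Q$ are incompressible in both handlebodies. It
follows that $E$ is irreducible.

Suppose that $\bd E$ has a compressing disc, and choose one which meets
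$Q$ in the least number of components. The intersection has no closed
curves, and it is non-empty because $P$ is incompressible. An outermost
arc cuts off a disc in $H$ or $H'$ whose boundary meets $\bd P$ in two
points. Two essential curves which meet in at most two points do not fill
$\Sigma$, so they have distance at most two. Hence the boundary of this
disc is inessential in $\Sigma$. The disc is then parallel to $\Sigma$
and an isotopy removes the arc, a contradiction.

Suppose that $E$ contains an incompressible torus, and isotope it to meet
$Q$ minimally. It cannot lie in a handlebody, so it meets $H$ in
incompressible annuli with boundary in $Q$. If one of them is not
boundary parallel, then a boundary compression gives an essential disc of
$H$ disjoint from it, and $d(\bd P,\D(H))\le2$. So each of them is
parallel to an annulus in $\Sigma$. Such an annulus cannot contain $P$,
so it lies in $Q$. We can then reduce the intersection, a contradiction.

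\emph{Step 3.} The exterior of $J$ in $M$ is $E\cup V_J$, glued along the
surface $\bd V$, which is incompressible on both sides. So it is
irreducible. Since $V_J$ has no essential annulus, an incompressible
torus can be isotoped off $\bd V$, and it is then parallel to
$\bd\nu(J)$. The exterior is not a Seifert manifold, since it has
non-empty boundary and contains a closed incompressible surface of genus
two. By Thurston's hyperbolization and Dehn filling theorems \cite{Th},
some surgery on $J$ gives a hyperbolic manifold $M'$. It $1$-dominates
$M$ by Lemma \ref{surgery}. By \eqref{amal} and Step 1,
$$g(M')\le(p+2)+c-2\le g(M)+c+2.$$
Thus $c_0=c+2$ has the required property.
\end{proof}

\section{Proof of the main results}\label{4}

\subsection{A surgery which lowers the genus}\label{4.1}
We begin with the last assertion of Theorem \ref{main}. Its proof is
independent of Section \ref{3}.

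\begin{proposition}\label{five}
The manifold $S\#S$, which has genus six, contains a null-homotopic knot
on which every integral surgery gives a manifold of genus at most five.
Each of these manifolds $1$-dominates $S\#S$.
\end{proposition}

\begin{proof}
We have $g(S\#S)=6$ by Theorem \ref{BZ} and \eqref{add}. By Lemma
\ref{null} there is a null-homotopic knot $K\subset S$ whose exterior $E$
has a Heegaard splitting of genus three. The knot $K\#K$ is
null-homotopic in $S\#S$, so by Lemma \ref{surgery} every surgery on it
$1$-dominates $S\#S$.

The exterior of $K\#K$ is the union of two copies $E_1,E_2$ of $E$ along
a meridional annulus $A$. Its boundary consists of the two annuli
$A_i=\bd E_i\setminus\Int A$. In an integral surgery, the meridian disc
of the new solid torus meets each meridian of the knot once. This solid
torus is therefore a product between $A_1$ and $A_2$, and the surgered
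manifold $M$ is the union of $E_1$ and $E_2$ along their whole boundary
tori (compare \cite{Go}). By \eqref{amal}, $g(M)\le3+3-1=5$.
\end{proof}

\subsection{From singular surfaces to degree one maps}\label{4.2}
In the rest of the paper $B_0$ and $B_1$ are disjoint balls in a closed
manifold $N$, and all singular surfaces are taken in
$$Y=N\setminus\Int B_1.$$
Note that $\pi_1Y=\pi_1N$. It is important that the homotopies take place
in $Y$, since this is what controls the degree.

\begin{proposition}\label{close}
Suppose that $\la\bd B_0;\gamma\ra=\la\bd B_1;\delta\ra$ for two
$m$-tuples $\gamma$ and $\delta$. Then $N$ is $1$-dominated by a manifold
of Heegaard genus at most $m$.
\end{proposition}

\begin{proof}
For $i=0,1$ let $C_i$ be an abstract compression body with $m$ handles
over $\bd B_i$, and let $U_i\co C_i\to Y$ be the extension of the
inclusion of $\bd B_i$ which defines the corresponding class. Then
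$H_i=B_i\cup C_i$ is a handlebody of genus $m$. By hypothesis there are a
homeomorphism $\varphi\co\bd H_0\to\bd H_1$ and a homotopy
$$G\co\bd H_0\times[0,1]\to Y$$
from $U_0|_{\bd H_0}$ to $U_1\circ\varphi$. The closed orientable
manifold
$$M=H_0\cup(\bd H_0\times[0,1])\cup_\varphi H_1$$
has a Heegaard splitting of genus $m$. Define $f\co M\to N$ to be the
inclusion on $B_0$ and on $B_1$, the map $U_i$ on $C_i$, and $G$ on
$\bd H_0\times[0,1]$. Everything outside $\Int B_1$ is mapped into $Y$.
So $f$ is a homeomorphism over $\Int B_1$, and its degree is $\pm1$.
\end{proof}

\subsection{Moving a surface along a chain}\label{4.3}
We write $1^l$ for the tuple which consists of $l$ trivial elements.

\begin{proof}[Proof of Theorem \ref{width}]
Put $r=r(N)$ and $w=w(N)$. Choose a chain of width $w$, marked as in
Subsection \ref{3.1}, and a generating tuple $x=(x_1,\dots,x_r)$ of
$\pi_1Y$. Let $p_j\le w$ be the genus of $F_j$, and consider the classes
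$$\Theta_j=\la F_j;\,x,\,1^{w-p_j}\ra,\qquad 0\le j\le k.$$
They all have genus $r+w$. We claim that $\Theta_{j-1}=\Theta_j$.

Suppose that $W_j$ is a compression body over $F_{j-1}$. It has
$l=p_j-p_{j-1}$ handles. Let $\delta=(\delta_1,\dots,\delta_l)$ be the
image of its basis in $\pi_1Y$. Lemma \ref{stack}, applied to the
inclusion $W_j\subset Y$, gives
$$\Theta_j=\la F_{j-1};\,\delta,\,x,\,1^{w-p_j}\ra.$$
By \eqref{nielsen} and Lemma \ref{invariance} this class equals
$\la F_{j-1};x,1^{l+w-p_j}\ra=\Theta_{j-1}$. If $W_j$ is a compression
body over $F_j$, the same argument applies with the two indices
exchanged. This proves the claim.

Consequently
$$\la\bd B_0;x,1^w\ra=\Theta_0=\Theta_k=\la\bd B_1;x,1^w\ra.$$
By Proposition \ref{close}, $N$ is $1$-dominated by a manifold $M$ of
genus at most $r+w$. The second assertion follows by applying Lemma
\ref{domains} to $M$ and composing the two maps.
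\end{proof}

For $N=S^{\#n}$, Theorem \ref{width} gives a domain of genus at most
$2n+3$. The null cores allow us to work with a single spare handle.

\begin{proof}[Proof of Theorem \ref{main}]
Let $N=S^{\#n}$. Then $g(N)=3n$ by Theorem \ref{BZ} and \eqref{add}.
Concatenating $n$ copies of the splitting of Lemma \ref{null}, we get a
chain with surfaces
$$R_0,\ \Sigma_1,\ R_1,\ \dots,\ \Sigma_n,\ R_n,$$
where the $R_i$ are spheres and the $\Sigma_i$ have genus three. The two
pieces adjacent to $\Sigma_i$ are the handlebodies of the $i$-th summand,
each with a ball removed. They are compression bodies over $R_{i-1}$ and
$R_i$. By Lemma \ref{null} we can mark them with bases whose images in
$\pi_1Y$ have the form $(\alpha_i,1)$ and $(\beta_i,1)$, where $\alpha_i$
and $\beta_i$ are pairs of elements.

Consider the classes of genus $2n+1$
$$\Theta_i=\la R_i;\,\beta_1,\dots,\beta_i,\,
\alpha_{i+1},\dots,\alpha_n,\,1\ra,\qquad0\le i\le n.$$
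Fix $i\ge1$ and put
$\gamma=(\beta_1,\dots,\beta_{i-1},\alpha_{i+1},\dots,\alpha_n)$.
By Lemma \ref{invariance} we may permute the entries of a tuple. Applying
Lemma \ref{stack} on each side of $\Sigma_i$, we get
$$\Theta_{i-1}=\la R_{i-1};\alpha_i,1,\gamma\ra=\la\Sigma_i;\gamma\ra
=\la R_i;\beta_i,1,\gamma\ra=\Theta_i.$$
Hence $\Theta_0=\Theta_n$. Since $R_0=\bd B_0$ and $R_n=\bd B_1$,
Proposition \ref{close} gives a degree one map $M\to N$ with
$g(M)\le2n+1$. The statement about surgery is Proposition \ref{five}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}]
Let $N_n$ be the hyperbolic manifolds of Lemma \ref{targets}. By Theorem
\ref{width}, $N_n$ is $1$-dominated by a hyperbolic manifold $M_n$ with
$$g(M_n)\le n\,r(X)+2g(X)+c_0\le g(N_n)-n+2g(X)+c_0.$$
For $n\ge4g(X)+2c_0$ the right hand side is at most $g(N_n)-n/2$. Since
$g(N_n)=n\,g(X)$, the theorem holds with $\varepsilon=1/(2g(X))$ after
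discarding the first terms of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{add} and \eqref{wsum}, the manifold $N^{\#n}$ has rank
$n\,r(N)$, genus $n\,g(N)$ and width at most $g(N)$. A degree one map is
surjective on fundamental groups, so Theorem \ref{width} gives
\begin{equation}\label{stable}
n\,r(N)\le g_1(N^{\#n})\le n\,r(N)+g(N).
\end{equation}
This proves (i).

If $g\le C\,r$ for all closed manifolds, then
$g(N)\le C\,r(N)\le C\,g(M)$ for every degree one map $M\to N$.
Conversely, if $g(N)\le C\,g(M)$ for every such map, then
$n\,g(N)\le C\,g_1(N^{\#n})$ for all $N$ and $n$. Dividing by $n$ and
using (i), we get $g(N)\le C\,r(N)$. This proves (ii).

For (iii), let $M_n$ be a manifold of least genus which $1$-dominates
$N^{\#n}$. Then
$$n\,\sigma(N)=\sigma(N^{\#n})\le\sigma(M_n)\le g(M_n)\le n\,r(N)+g(N)$$
by \eqref{stable}, and we let $n$ tend to infinity.
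\end{proof}

\begin{thebibliography}{BW2}

\bibitem[BW1]{BW1} M. Boileau and S. Wang, \emph{Non-zero degree maps and
surface bundles over $S^1$}, J. Differential Geom. 43 (1996), 789--806.

\bibitem[BW2]{BW2} M. Boileau and S. Wang, \emph{Degree one maps between
small $3$-manifolds and Heegaard genus}, Algebr. Geom. Topol. 5 (2005),
1433--1450.

\bibitem[BZ]{BZ} M. Boileau and H. Zieschang, \emph{Heegaard genus of
closed orientable Seifert $3$-manifolds}, Invent. Math. 76 (1984),
455--468.

\bibitem[BG]{BG} R. Brooks and W. Goldman, \emph{Volumes in Seifert
space}, Duke Math. J. 51 (1984), 529--545.

\bibitem[CG]{CG} A. Casson and C. McA. Gordon, \emph{Reducing Heegaard
splittings}, Topology Appl. 27 (1987), 275--283.

\bibitem[DW]{DW} P. Derbez and S. Wang, \emph{Graph manifolds have
virtually positive Seifert volume}, J. London Math. Soc. 86 (2012),
17--35; arXiv:0909.3489.

\bibitem[DT]{DT} N. Dunfield and W. Thurston, \emph{Finite covers of
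random $3$-manifolds}, Invent. Math. 166 (2006), 457--521.

\bibitem[Go]{Go} C. McA. Gordon, \emph{Dehn surgery and satellite knots},
Trans. Amer. Math. Soc. 275 (1983), 687--708.

\bibitem[Gr]{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ.
Math. IH\'ES 56 (1982), 5--99.

\bibitem[Ha]{Ha} W. Haken, \emph{Some results on surfaces in
$3$-manifolds}, Studies in Modern Topology, Math. Assoc. Amer., 1968,
39--98.

\bibitem[He]{He} J. Hempel, \emph{$3$-manifolds as viewed from the curve
complex}, Topology 40 (2001), 631--657.

\bibitem[L1]{L1} T. Li, \emph{Heegaard surfaces and the distance of
amalgamation}, Geom. Topol. 14 (2010), 1871--1919.

\bibitem[L2]{L2} T. Li, \emph{Rank and genus of $3$-manifolds}, J. Amer.
Math. Soc. 26 (2013), 777--829.

\bibitem[L3]{L3} T. Li, \emph{Heegaard genus, degree-one maps, and
amalgamation of $3$-manifolds}, J. Topol. 15 (2022), 1540--1579.

\bibitem[Lv]{Lv} C. Livingston, \emph{Stabilizing surface symmetries},
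Michigan Math. J. 32 (1985), 249--255.

\bibitem[Ma]{Ma} H. Masur, \emph{Measured foliations and handlebodies},
Ergodic Theory Dynam. Systems 6 (1986), 99--116.

\bibitem[Mc]{Mc} D. R. McMillan, \emph{Homeomorphisms on a solid torus},
Proc. Amer. Math. Soc. 14 (1963), 386--390.

\bibitem[My]{My} R. Myers, \emph{Excellent $1$-manifolds in compact
$3$-manifolds}, Topology Appl. 49 (1993), 115--127.

\bibitem[S1]{S1} M. Scharlemann, \emph{Heegaard splittings of compact
$3$-manifolds}, Handbook of Geometric Topology, North-Holland, 2002,
921--953.

\bibitem[S2]{S2} M. Scharlemann, \emph{Proximity in the curve complex:
boundary reduction and bicompressible surfaces}, Pacific J. Math. 228
(2006), 325--348.

\bibitem[S3]{S3} M. Scharlemann, \emph{A strong Haken theorem}, Algebr.
Geom. Topol. 24 (2024), 717--753.

\bibitem[ST]{ST} M. Scharlemann and A. Thompson, \emph{Thin position for
$3$-manifolds}, Contemp. Math. 164 (1994), 231--238.

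\bibitem[SW]{SW} J. Schultens and R. Weidmann, \emph{On the geometric and
the algebraic rank of graph manifolds}, Pacific J. Math. 231 (2007),
481--510.

\bibitem[Th]{Th} W. Thurston, \emph{Three dimensional manifolds, Kleinian
groups and hyperbolic geometry}, Bull. Amer. Math. Soc. 6 (1982),
357--381.

\bibitem[W]{W} S. Wang, \emph{Non-zero degree maps between
$3$-manifolds}, Proceedings of the ICM (Beijing, 2002), Vol. II,
457--468.

\bibitem[Z]{Z} H. Zieschang, \emph{\"Uber einfache Kurven auf
Vollbrezeln}, Abh. Math. Sem. Univ. Hamburg 25 (1962), 231--250.

\end{thebibliography}

\end{document}
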